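\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,booktabs,enumerate,xspace}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\ALG}{\textnormal{\textsc{Alg}}\xspace}
\newcommand{\OPT}{\textnormal{\textsc{Opt}}\xspace}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\PC}{\operatorname{PC}}
\newcommand{\delay}{\operatorname{delay}}
\newcommand{\fin}{\mathrm{final}}
\renewcommand{\O}{\mathcal O}

\title{\bfseries Adding Instead of Multiplying:\\ Deterministic $k$-Server with Delay and Deadlines\\ on Every Metric}
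\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $k$-server problem with delay or deadlines, which extends paging with delay to an arbitrary metric space on $n$ points. We give a deterministic online algorithm with competitive ratio $\O(k+k^{o(1)}\log n)$, which is $\O(k+\log^{1+o(1)}n)$. Consequently, for every fixed $\varepsilon>0$, the deterministic competitive ratio is $\Theta(k)$ on every metric with $k\geq\log^{1+\varepsilon}n$, just as it is without delay. The best previous bound for general metrics and general delay functions was $\O(k\log^5n)$ and required randomization. A deterministic bound with polylogarithmic dependence on $n$ was known on general metrics only for one server.

A second algorithm is $\O(k\log k+\log n)$-competitive. It extends the best known single-server ratio of $\O(\log n)$ to $\log n/\log\log n$ servers. Both algorithms use a work function to put a price on every point. The main step of the analysis bounds the total variation of these prices along the trajectories of the offline servers.
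\end{abstract}

\section{Introduction}

In the $k$-server problem~\cite{MMS90}, an online algorithm moves $k$ servers through a metric space to visit requested points, and it pays the distance traveled. Paging is the special case of a uniform metric. The deterministic competitive ratio of paging is $k$~\cite{ST85}, and a long line of work has shown that other metrics are no harder. Koutsoupias and Papadimitriou~\cite{KP95} proved that the work function algorithm is $(2k-1)$-competitive on every metric, and Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ26} recently improved this to $k$.

Azar et al.~\cite{AGGP21} introduced a version in which requests may wait, either until a deadline or at a cost that grows with time. Here, too, paging is well understood. Melnyk, Thelen and Wang~\cite{MTW26} proved deterministic ratios of $2k+2$ for delay and $k+1$ for deadlines, both within one of optimal. The step from paging to general metrics, however, has been missing. Azar et al.\ obtain $\O(k\log^5n)$ through a random tree embedding, and Touitou~\cite{Tou23} obtains $\O(\log n)$ deterministically for a single server. To our knowledge, no deterministic ratio polylogarithmic in $n$ was known on general metrics even for two servers. The following example shows that the approach used for paging does not carry over.

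\begin{example}
Consider the rule that hands each request to a classical $k$-server algorithm when its deadline expires. Take $k$ anchor points, which initially hold the servers, and a cluster of $m$ further points. Distances within the cluster are $1/m$, and all other distances are $1$. At time $0$, every cluster point is requested, with deadlines $1,\dots,m$. Shortly after each of these deadlines, all anchors are requested with immediate deadlines. At each of the times $1,\dots,m$, some server is in the cluster, so some anchor is uncovered and has to be revisited. The rule therefore pays at least $m$. An offline schedule tours the cluster at time $0$ and pays less than $3$.
\end{example}

The established remedy is to serve additional requests ahead of time. Its known analyses on general metrics charge each offline move at logarithmically many distance scales. If these charges enter the instance given to a $k$-server algorithm, they are multiplied by $k$. We show that the two losses can be kept apart almost entirely.

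\paragraph*{Our results}
Our main result is a deterministic algorithm for every finite metric. Like all upper bounds for general metrics in Table~\ref{tab:results}, it is clairvoyant: it learns the delay function of a request on arrival.

\begin{theorem}\label{thm:main}
On every $n$-point metric, there is a deterministic algorithm for $k$-server with delay or deadlines that is strictly $\O\bigl(k+2^{\O(\sqrt{\log k})}\log n\bigr)$-competitive.
\end{theorem}

For $k\geq\log^2n$, the first term dominates, and for smaller $k$, the second term is at most $\log^{1+o(1)}n$. The ratio is thus always $\O(k+\log^{1+o(1)}n)$. The classical lower bound of $k$ holds on every metric with more than $k$ points~\cite{MMS90}, and it applies here because requests can be made urgent. Hence, for every fixed $\varepsilon>0$, Theorem~\ref{thm:main} is optimal up to a constant factor on every metric with $k<n\leq 2^{k^{1-\varepsilon}}$.

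For few servers, a second algorithm removes the factor in front of $\log n$.

\begin{theorem}\label{thm:few}
On every $n$-point metric, there is a deterministic algorithm for $k$-server with delay or deadlines that is strictly $\O(k\log k+\log n)$-competitive.
\end{theorem}

Together, the theorems give the ratio $\O(k+\log n)$ unless $k$ lies between $\log n/\log\log n$ and $\log^{1+\varepsilon}n$. In that range, they lose a further factor of $\O(\log\log n)$.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
Metric & Problem & Algorithm & Upper bound & Reference\\
\midrule
uniform & delay & deterministic & $2k+2$ & \cite{MTW26}\\
HST of depth $h$ & delay & deterministic & $\O(kh^4)$ & \cite{AGGP21}\\
general & delay, $k=1$ & deterministic & $\O(\log n)$ & \cite{Tou23}\\
general & delay & randomized & $\O(k\log^5n)$ & \cite{AGGP21}\\
general & deadlines & randomized & $\mathrm{poly}\log(n,\Delta)$ & \cite{GKP21}\\
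\midrule
general & delay & deterministic & $\O(k+k^{o(1)}\log n)$ & Theorem~\ref{thm:main}\\
general & delay & deterministic & $\O(k\log k+\log n)$ & Theorem~\ref{thm:few}\\
\bottomrule
\end{tabular}
\caption{Competitive ratios for $k$-server with delay or deadlines. HST stands for hierarchically separated tree, and $\Delta$ is the aspect ratio of the metric. Every deterministic algorithm has ratio at least $k$.}
\label{tab:results}
\end{table}

Both algorithms have two layers. The first layer (Section~\ref{sec:prices}) feeds selected points to a classical work function, which assigns a price to each point. A point is selected only on account of requests during whose lifetime its price has hardly changed. This makes the charges to the offline optimum disjoint across all scales, so the classical instance has optimal cost $\O(\OPT)$. We deduce that the prices at the offline servers have total variation $\O(k)\cdot\OPT$.

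The second layer serves requests by round trips, which the work function never sees. Their cost is charged to offline movement, offline delay and price variation. In Section~\ref{sec:many}, only the offline movement is charged a logarithmic number of times, and the variation is charged a constant number of times. Section~\ref{sec:few} uses a different second layer.

\paragraph*{Related work}
Preemptive service in order of urgency was used by Azar et al.~\cite{AGGP21}, whose results include a deterministic $\O(k)$ bound for weighted paging with delay. Azar and Touitou improved the single-server bound to $\O(\log^2n)$ with randomization~\cite{AT19}. For network design with delay, they introduced request levels, growing budgets and the use of prize-collecting solutions~\cite{AT20}. Section~\ref{sec:few} follows their level scheme.

The closest earlier work is Touitou's single-server algorithm~\cite{Tou23}. From it we take services in balls of growing radius, the certification of a service by a request that it leaves behind, the charging to disjoint space-time cylinders, and the idea of disregarding very short distances to avoid a dependence on $\Delta$. With several servers, an expensive service no longer certifies offline movement, because the optimum may have many servers resting in the ball. The prices, and budgets that grow faster than radii, are our means of paying for such servers.

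The first layer uses the duality lemma of Koutsoupias and Papadimitriou~\cite{KP95}. Evaluating a potential at the positions of the offline servers follows Koutsoupias~\cite{Kou99}, and our servers move by the generalized work function rule (see, e.g., \cite{Bur96,Sit14}).

Gupta, Kumar and Panigrahi gave randomized algorithms for $k$-server with deadlines~\cite{GKP21} and for weighted paging with delay~\cite{GKP22}. The latter paper replaces delay by time windows with penalties, as we do. Born, Disser and Thelen~\cite{BDT26} and Naor and Tsachor~\cite{NT26} recently obtained the optimal randomized ratio $\O(\log k)$ for weighted paging with delay. Naor and Tsachor also separate the choice of a configuration from a service problem with time-dependent opening costs, in their case on a star.

\section{Model and notation}\label{sec:model}

Let $(V,d)$ be a metric space with $n$ points, and let $1\leq k<n$. We write $B(x,R)$ for the closed ball of radius $R$ around $x$. A \emph{tree} has its vertices in $V$, and its length is the sum of the distances along its edges. A \emph{configuration} is a multiset of $k$ points. For configurations $X$ and $Y$, let $d(X,Y)$ be the cost of a minimum matching between them, and let $d(x,X)$ be the distance from $x$ to the nearest point of $X$. All schedules start in the same configuration $C_0$. Moves take no time, and several moves may be made at one instant.

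An instance of \emph{$k$-server with delay} is a finite sequence of requests. Request $i$ has a point $v_i$, an arrival time $a_i$, and a continuous, nondecreasing, unbounded function $\delay_i$ with $\delay_i(0)=0$. All three are revealed at time $a_i$. The request is served at the first time $s\geq a_i$ at which a server is at $v_i$, and it then costs $\delay_i(s-a_i)$. A schedule must serve all requests, and it pays its movement plus its delay costs. In \emph{$k$-server with deadlines}, each request instead has to be served by a deadline revealed on arrival, and only movement is paid. An algorithm is \emph{strictly $c$-competitive} if $\ALG\leq c\cdot\OPT$ on every instance.

\paragraph*{Windows with penalties}
We treat both problems through a third one. A \emph{demand} $q$ has a point $v_q$, a closed time window from its \emph{release} to its \emph{deadline}, and a penalty $\pi_q\in(0,\infty]$. It is revealed at its release. A schedule \emph{meets} $q$ if it has a server at $v_q$ at some time in the window. Otherwise it \emph{misses} $q$ and pays $\pi_q$ in addition to its movement. For a set $Q$ of demands, $\pi(Q)$ is its total penalty, and $Q\cap B(x,R)$ is the set of its demands located in $B(x,R)$.

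\begin{lemma}[Reduction]\label{lem:reduction}
A strictly $c$-competitive algorithm for demands yields a strictly $c$-competitive algorithm for deadlines and a strictly $(2c+1)$-competitive algorithm for delay.
\end{lemma}

\begin{proof}
A request with a deadline is a demand with infinite penalty. For delay, let $d_{\min}$ and $d_{\max}$ be the smallest and largest positive distances, and put $\varepsilon_i=d_{\min}/(2i^2)$. For request $i$, let $L$ be the least integer with $2^L\varepsilon_i\geq2d_{\max}$. For $j=0,\dots,L$, let $b_j$ be the first time at which its delay cost reaches $2^j\varepsilon_i$. Create a demand at $v_i$ with window $[a_i,b_j]$, whose penalty is $2^j\varepsilon_i$ for $j<L$ and infinite for $j=L$. We run the given algorithm on these demands.

Suppose that request $i$ is served at time $s$. If $s\leq b_0$, no penalty is paid and the delay cost is at most $\varepsilon_i$. If $b_j<s\leq b_{j+1}$, the penalties sum to $(2^{j+1}-1)\varepsilon_i$ and the delay cost lies in $[2^j\varepsilon_i,2^{j+1}\varepsilon_i]$. In both cases, the delay cost exceeds the penalties by at most $\varepsilon_i$, and the penalties are at most twice the delay cost. If an offline schedule has $s>b_L$, we add a round trip to $v_i$ at time $a_i$, which costs no more than the delay it saves.

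Thus, the demand instance has optimum at most $2\OPT$, and $\ALG\leq2c\cdot\OPT+d_{\min}$. If some request lies outside $C_0$, then $\OPT\geq d_{\min}$. Otherwise, the demand instance has optimum $0$, so the algorithm never moves and pays nothing.
\end{proof}

From now on, we work only with demands.

\paragraph*{Dense sets}
The next definition takes the place of the threshold rule from paging.

\begin{definition}
Let $u>0$. A set $Q$ of demands is \emph{$u$-dense at $z\in V$} if $\pi(Q\cap B(z,\delta))\geq\delta$ for all $\delta\in(0,u]$.
\end{definition}

Since $V$ is finite, such a point $z$ carries a demand of $Q$. Density is preserved when $Q$ is enlarged or $u$ is decreased.

\begin{lemma}[Heavy trees contain dense points]\label{lem:dense}
If the demands of $Q$ lie on a tree of length $\ell$ and $Q$ is not $u$-dense at any point, then $\pi(Q)<2\ell+u$.
\end{lemma}

\begin{proof}
Walk around the tree and give each vertex the position in $[0,2\ell]$ of its first visit. Let $z$ be the first vertex and $p$ its position. There is $\delta\in(0,u]$ with $\pi(Q\cap B(z,\delta))<\delta$, so the vertices with positions in $[p,p+\delta]$ carry penalty less than $\delta$. Repeat with the first vertex beyond $p+\delta$. The resulting intervals are disjoint, lie in $[0,2\ell+u]$, and cover all positions of vertices.
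\end{proof}

\paragraph*{Timing convention}
Fix an instance and an optimal offline schedule. Let $M$ be its movement cost and $P$ its penalty cost, so that $\OPT=M+P$. We write $P(Q)$ for the penalty it pays on the demands in $Q$.

We divide the execution into \emph{steps}. At each time, there is first one step for each release, and then one step for each move of a single offline server. Afterwards, the expiring deadlines are processed one by one, with ties broken by order of release. For each of them, the online algorithm makes some \emph{probes}, one per step, followed by one \emph{deadline step}. We identify the window of a demand with the interval of steps from its release step to its deadline step. A subscript $t$ refers to the state after step $t$, and step $0$ is the initial state. The offline configuration is $Y_t$, and the position of offline server $s$ is $y^s_t$. The online algorithm does not depend on the offline steps.

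\section{Prices from the work function}\label{sec:prices}

\subsection{The probing algorithm}

The algorithm maintains the work function $w$ of an auxiliary instance of the classical $k$-server problem. Initially, $w(X)=d(C_0,X)$. To \emph{probe} a point $x$ means to append a request at $x$ to this instance, which replaces $w$ by
\[
 w^x(X)=\min_{y\in X}\bigl(w(X-y+x)+d(x,y)\bigr).
\]
Work functions are nonnegative and satisfy $|w(X)-w(Y)|\leq d(X,Y)$. Consequently,
\begin{equation}\label{eq:increase}
 0\leq w^x(X)-w(X)\leq2d(x,X).
\end{equation}
The \emph{price} of $x$ is half the largest increase that probing $x$ would cause:
\[
 \rho(x)=\tfrac12\max_X\bigl(w^x(X)-w(X)\bigr).
\]
The online servers rest in a configuration $A$, called the \emph{base}. Initially, $A=C_0$. After each probe, they move to a configuration $X$ that minimizes $w(X)+\frac12d(A,X)$ for the updated $w$, and $X$ becomes the new base.

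When the deadline of a demand is processed, we call this demand and all demands with earlier deadlines \emph{due}, whether or not the algorithm has met them. A point $x$ with current price $r>0$ is \emph{critical} if there is a past release step $a$ such that
\begin{enumerate}[(i)]
\item $\rho_t(x)\in[r/2,2r]$ for every step $t$ from $a$ until now, and
\item the due demands released at step $a$ or later are $(r/8)$-dense at $x$.
\end{enumerate}
As long as there is a critical point, the algorithm probes one. It then proceeds to the deadline step. In that step, the second layer may send servers on round trips, but it changes neither $w$ nor $A$.

\begin{lemma}[Properties of prices]\label{lem:prices}
The following hold throughout the execution.
\begin{enumerate}
\item The function $\rho$ is $1$-Lipschitz. It is initially zero on $C_0$, and $\rho(x)=0$ right after $x$ is probed.
\item Every point $x$ satisfies $d(x,A)\leq4\rho(x)$.
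\item The total movement of the base is at most $4$ times the sum of the prices of the probed points, each taken just before its probe.
\end{enumerate}
\end{lemma}

\begin{proof}
Each term in the definition of $w^x(X)$ is $2$-Lipschitz in $x$, so $\rho$ is $1$-Lipschitz. For $x\in C_0$, choosing $y$ as the partner of $x$ in a minimum matching of $C_0$ and $X$ shows that initially $w^x=w$. By~\eqref{eq:increase}, $w^x$ and $w$ agree on configurations containing $x$, and hence $(w^x)^x=w^x$.

By the choice of the base and the triangle inequality, $w(A)\leq w(X)+\frac12d(A,X)$ for all $X$. Applying this to $X=A-y+x$ gives $w^x(A)\geq w(A)+\frac12d(x,A)$, which is the second item.

If a probe of $x$ moves the base from $A$ to $A'$, then
\[
 w^x(A')+\tfrac12d(A,A')\leq w^x(A)\leq w(A)+2\rho(x).
\]
The value $w(A)$ starts at $0$ and stays nonnegative. Summing over the probes gives the third item.
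\end{proof}

By the first item, a probed point cannot be critical again before the next release. Thus, at most $n$ probes precede each deadline step. The second layer uses the absence of critical points in the following form.

\begin{lemma}[Dense sets force price changes]\label{lem:change}
Let $Q$ be $u$-dense at $z$. Let $a$ be the first release step and $t$ the last deadline step of a demand in $Q$. If $0<\rho_t(z)\leq8u$, then some step $t'\in[a,t]$ satisfies $|\rho_{t'}(z)-\rho_t(z)|>\rho_t(z)/2$.
\end{lemma}

\begin{proof}
Otherwise, $z$ would be critical just before step $t$.
\end{proof}

\subsection{An upper bound on the variation of prices}

For a probe of $x$ at step $t$, let $r=\rho_{t-1}(x)$, and define its \emph{error} as $e=\min\{r/8,\,d(x,Y_t)\}$. The next lemma is the reason why no logarithm is multiplied by $k$.

\begin{lemma}[Probe accounting]\label{lem:errors}
The errors of all probes sum to at most $2\OPT$. Moreover, $w_\fin(Y_\fin)\leq33\OPT$.
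\end{lemma}

\begin{proof}
Associate with a probe the cylinder $B(x,r/8)\times[a,t]$, where $a$ is a release step that makes $x$ critical. We claim that these cylinders are pairwise disjoint. Let a later probe have parameters $x',r',a',t'$, and suppose that the two intervals intersect. Since $a'$ is a release step, $a'<t<t'$. Condition~(i) for the later probe therefore applies to the steps $t-1$ and $t$. As $\rho_t(x)=0$, we get
\[
 r'/2\leq\rho_t(x')\leq d(x,x')
 \qquad\text{and}\qquad
 r\leq\rho_{t-1}(x')+d(x,x')\leq2r'+d(x,x')\leq5d(x,x').
\]
Hence $(r+r')/8<d(x,x')$, so the balls are disjoint.

Now fix a probe with $e>0$. By condition~(ii), the due demands in $B(x,e/2)$ that were released during $[a,t]$ have total penalty at least $e/2$. If \OPT misses all of them, it pays $e/2$ for demands released inside the cylinder. Otherwise, an offline server is in $B(x,e/2)$ at some step of $[a,t]$; here we use that no offline move lies between $t$ and the next deadline step. At step $t$, this server is at distance at least $e$ from $x$. Its moves until it first reaches that distance start inside the cylinder and have total length at least $e/2$. The first claim follows by disjointness.

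The quantity $w_t(Y_t)$ starts at $0$. An offline move raises it by at most the length of the move. By~\eqref{eq:increase} and the definition of the price, a probe raises it by at most $\min\{2r,2d(x,Y_t)\}\leq16e$. Thus, $w_\fin(Y_\fin)\leq M+32\OPT$.
\end{proof}

Let $g_s(t)=\rho_t(y^s_t)$ be the price at the position of offline server $s$. Note that $g_s(0)=0$. Define
\[
 \Var=\sum_{s=1}^k\sum_{t\geq1}|g_s(t)-g_s(t-1)|.
\]

\begin{proposition}\label{prop:variation}
We have $\Var\leq38k\cdot\OPT$, and the total movement of the base is $\O(k)\cdot\OPT$.
\end{proposition}

\begin{proof}
Write $\sigma(x,X)=\sum_{y\in X}d(x,y)$, and let
\[
 T(x)=\min_X\bigl(w(X)-\sigma(x,X)\bigr),\qquad T^+(x)=\min_X\bigl(w^x(X)-\sigma(x,X)\bigr).
\]
The duality lemma~\cite{KP95} states that a configuration minimizing $w(X)-\sigma(x,X)$ also minimizes $w^x(X)-\sigma(x,X)$ and maximizes $w^x(X)-w(X)$. Therefore, $\rho=(T^+-T)/2$. We use the potential
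\[
 \Phi=(T^++T)/2=T+\rho.
\]
It is $(k+1)$-Lipschitz, since $T$ is $k$-Lipschitz. A probe does not decrease any value of $w$, so it does not decrease any value of $T$ or $T^+$. Hence, at every probe and for every point $y$,
\[
 |\Delta\rho(y)|\leq\Delta\Phi(y).
\]

Fix an offline server $s$, with positions $y_t$ and total movement $M_s$. Its moves change $g_s$ by at most $M_s$ in total, and they change $\Phi_t(y_t)$ by at most $(k+1)M_s$. The variation of $g_s$ is therefore at most
\[
 \Phi_\fin(y_\fin)-\Phi_0(y_0)+(k+2)M_s.
\]
Since $y_\fin\in Y_\fin$, inequality~\eqref{eq:increase} gives
\[
 \Phi_\fin(y_\fin)\leq T^+_\fin(y_\fin)\leq w_\fin(Y_\fin)-\sigma(y_\fin,Y_\fin).
\]
The triangle inequality gives $\Phi_0(y_0)\geq T_0(y_0)\geq-\sigma(y_0,C_0)$, as well as $\sigma(y_0,C_0)-\sigma(y_\fin,Y_\fin)\leq kM_s+M$. So the variation of $g_s$ is at most $w_\fin(Y_\fin)+(2k+2)M_s+M$. Summing over $s$ and using Lemma~\ref{lem:errors} yields $\Var\leq33k\cdot\OPT+(3k+2)M\leq38k\cdot\OPT$.

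For the base, consider a probe of a point $x$ with price $r$. Either its error is $r/8$, or some offline server $s$ is within distance $r/8$ of $x$. In the latter case, the probe lowers $g_s$ from at least $7r/8$ to at most $r/8$. The prices of the probed points thus sum to at most $16\OPT+\frac43\Var$, and Lemma~\ref{lem:prices} completes the proof.
\end{proof}

\section{The upper bound for many servers}\label{sec:many}

\subsection{The sweep algorithm}

The second layer serves groups of demands in round trips, which we call \emph{sweeps}. A sweep has a radius and a budget. If a demand that it leaves behind reaches its deadline, a larger sweep may follow. Once the budget exceeds $k$ times the radius by a constant factor, resting offline servers cannot explain why it was exhausted. We choose the parameters so that this happens before the radius reaches the local price.

\paragraph*{Types}
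Let $H=\lceil\sqrt{\log_2(2k)}\,\rceil\geq1$. A \emph{scale} is an integer power of ten. A \emph{type} is a pair $(r,h)$ of a scale $r$ and an integer $0\leq h\leq H$. Its radius $R$ and budget $\beta$ are given by
\[
 R(r,h)=10^{h-H-2}\,r,\qquad \beta(r,0)=r,\qquad \beta(r,h)=4^{H-h+1}\beta(r,h-1)\quad(h\geq1).
\]
In particular,
\begin{equation}\label{eq:parameters}
 R(r,h)\leq r/100,\qquad \beta(r,h)\geq r,\qquad \beta(r,H)=2^{H(H+1)}r\geq2kr.
\end{equation}
The \emph{successor} of $(r,h)$ is $(r,h+1)$ if $h<H$, and $(10r,H)$ if $h=H$. In both cases, the radius grows by a factor of ten. A type is \emph{beyond} $\theta$ if it is obtained from $\theta$ by taking successors one or more times. The \emph{chain} of scale $r$ is the sequence of successive types
\[
 (r,0),\ (r,1),\ \dots,\ (r,H),\ (10r,H),\ (100r,H),\ \dots
\]

\paragraph*{Sweeps}
A demand is \emph{open} from its release until the algorithm \emph{closes} it, either by meeting it or by accepting its penalty. An open demand collects \emph{marks}, each of which is a type. Marks are never removed. For a point $x$ and a set $Q$ of demands, let $\PC_x(Q)$ be the prize-collecting Steiner tree cost: the minimum, over trees containing $x$, of the length of the tree plus the penalties of the demands of $Q$ that are not on it.

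A sweep of type $\theta$, with center $x$, radius $R$ and budget $\beta$, works as follows. Its \emph{candidates} are the open demands in $B(x,5R)$ that have no mark equal to or beyond $\theta$. Sort them by deadline. The \emph{batch} is the shortest prefix $Q$ with $\PC_x(Q)>\beta$, or the whole list if there is no such prefix. The nearest server goes to $x$, walks around a tree attaining $\PC_x(Q)$, and returns to the base. All demands of the batch are closed, and those not on the tree are counted as missed. All other candidates receive the mark $\theta$.

\paragraph*{The deadline step}
Consider the deadline step of a demand $q$. If $q$ is closed, nothing happens. If $q$ is open and $\rho(v_q)=0$, then a server is at $v_q$ by Lemma~\ref{lem:prices}, and $q$ is closed at no cost. Otherwise, let $r$ be the scale with $r\leq\rho(v_q)<10r$, and apply one of two rules.
\begin{enumerate}
\item Suppose that $q$ has a mark on the chain of scale $r$. Let $\theta$ be the one furthest along the chain. Perform a sweep with center $v_q$ whose type is the successor of $\theta$. Its \emph{parent} is the sweep that gave $q$ the mark $\theta$.
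\item Suppose that $q$ has no such mark. Let $D$ consist of $q$ and all demands in $B(v_q,R(r,0))$ that were dropped at scale $r$ since the release of $q$. If $D$ is $2r$-dense at some point, perform a sweep of type $(r,0)$ with center $v_q$. We call this sweep \emph{initial} and $D$ its \emph{cause}. Otherwise, close $q$ and accept its penalty; we say that $q$ is \emph{dropped at scale $r$}.
\end{enumerate}
If a sweep is performed, then $q$ is its \emph{trigger}. The trigger is the first candidate and belongs to the batch. Hence, every demand is closed by its deadline. A demand with infinite penalty is always met: it makes $D$ dense, and no solution of finite cost leaves it off the tree.

\begin{observation}\label{obs:cost}
A sweep with budget $\beta$ costs at most $84\beta$. Indeed, the trip to the center and back costs at most $8\rho(v_q)<80r\leq80\beta$. The last demand of the batch can be attached to the center by an edge of length at most $5R$, so $\PC_x(Q)\leq\beta+5R\leq2\beta$. The walk and the penalties cost at most twice this amount.
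\end{observation}

\subsection{Cost analysis}

It remains to bound the penalties of the dropped demands and the sum of the budgets. We first split the offline movement and the price variation among the scales.

The \emph{$R$-weight} of a move of length $\ell$ is $0$ if $\ell<R/(2n)$, and $\min\{\ell,R\}$ otherwise. In any forest of moves, those of weight zero have total length less than $R/2$. Let $W(R)$ be the total $R$-weight of the offline moves. Further, let $g_s^r$ be the function $g_s$ clipped to the interval $[r/2,11r]$, and let $\Var_r$ be the sum of the variations of $g_1^r,\dots,g_k^r$.

\begin{lemma}[Summing over scales]\label{lem:scales}
With both sums ranging over all scales, $\sum_RW(R)=\O(\log n)\cdot M$ and $\sum_r\Var_r\leq2\Var$.
\end{lemma}

\begin{proof}
For a move of length $\ell$, the scales $R\leq\ell$ contribute at most $10\ell/9$ in total. The $\O(\log n)$ scales in $(\ell,2n\ell]$ contribute $\ell$ each, and larger scales contribute nothing. The second claim holds because no number lies in more than two of the intervals $[r/2,11r]$.
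\end{proof}

\paragraph*{Charging the dropped demands}

\begin{lemma}[Drop accounting]\label{lem:drops}
The dropped demands have total penalty at most $P+\O(\Var)+\O(10^H\log n)\cdot M$.
\end{lemma}

\begin{proof}
The dropped demands that \OPT misses contribute at most $P$. For the others, fix a scale $r$ and let $R=R(r,0)$.

For each offline server $s$, partition the steps greedily into intervals, called \emph{blocks}. A block $[a,b]$ is made as long as possible subject to two conditions: the moves of $s$ in $(a,b]$ have total $R$-weight less than $R/2$, and the variation of $g_s^r$ on $[a,b]$ is less than $r/4$. If $s$ has $N_s$ blocks, then maximality gives
\[
 \sum_s(N_s-1)\leq2W(R)/R+4\Var_r/r.
\]
The points that $s$ occupies during a block lie on a tree of length less than $R$.

Consider a demand that is dropped at scale $r$ and met by \OPT. Assign it to a server that meets it and to a block in which this happens. Its window contains the first step of the block, or contains the last step, or lies inside the block. We show that each of these three classes has total penalty less than $2R+2r$. By Lemma~\ref{lem:dense}, it suffices to show that the class is not $2r$-dense at any point. Let $q$ be the demand of the class with the last deadline step $t$.

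In the first two classes, all windows share a step. The other demands of the class were therefore dropped after the release of $q$, and they lie in $B(v_q,R)$. So the class is contained in the set $D$ formed at step $t$. As $q$ was dropped, $D$ is not $2r$-dense at any point.

In the third class, $t$ lies in the block. Since $r\leq\rho_t(v_q)<10r$ and $R\leq r/100$, every point $z$ that $s$ occupies in the block has $\rho_t(z)\in[0.99r,10.01r]$. This includes $g_s(t)$. As $g_s^r$ varies by less than $r/4$, the clipping has no effect in the block. Every step $t'$ of the block thus satisfies $|\rho_{t'}(z)-\rho_t(z)|<r/4+2R<\rho_t(z)/2$. By Lemma~\ref{lem:change}, the class is not $2r$-dense at $z$.

Each block is therefore assigned penalty less than $7r$. If $N_s=1$, then $g_s(0)=0$ implies that $g_s$ stays below $3r/4$. All points that $s$ occupies then always have price less than $r$, and nothing is assigned to $s$. Otherwise, $N_s\leq2(N_s-1)$. The total penalty assigned at scale $r$ is hence at most
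\[
 14r\sum_s(N_s-1)\leq28\cdot10^{H+2}\,W(R)+56\Var_r.
\]
Summing over $r$ with Lemma~\ref{lem:scales} proves the claim.
\end{proof}

\paragraph*{Cylinders}
For a sweep $\mu$, write $x_\mu$, $R_\mu$, $\beta_\mu$ and $Q_\mu$ for its center, radius, budget and batch. Its \emph{history} $Z_\mu$ is its cause if $\mu$ is initial, and $Z_\lambda\cup Q_\lambda$ if $\mu$ has parent $\lambda$. Let $J_\mu$ be the interval from the first release step of a demand in $Z_\mu$ to the step of $\mu$. The \emph{cylinder} of $\mu$ is $B(x_\mu,2R_\mu)\times J_\mu$.

\begin{lemma}[Properties of cylinders]\label{lem:cylinders}
The sweeps have the following properties.
\begin{enumerate}
\item Every demand in $Z_\mu$ lies in $B(x_\mu,R_\mu)$, and its window is contained in $J_\mu$.
\item Sweeps of the same type have disjoint cylinders.
\item No sweep is the parent of two sweeps, and no demand belongs to two causes.
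\end{enumerate}
\end{lemma}

\begin{proof}
The first item is immediate for initial sweeps. Suppose that $\mu$ has parent $\lambda$. The trigger of $\mu$ was a candidate of $\lambda$ outside the batch. Hence $d(x_\mu,x_\lambda)\leq5R_\lambda=R_\mu/2$, and all deadlines in $Q_\lambda$ precede $\mu$. By induction, $Z_\lambda\cup Q_\lambda$ lies in $B(x_\lambda,R_\mu/2)$, and the item follows.

For the second item, let $\mu$ precede $\mu'$, both of type $\theta$ and radius $R$, with $d(x_\mu,x_{\mu'})\leq4R$. Call a demand \emph{old} if it lies in $B(x_{\mu'},R)$ and was released before $\mu$. We have to show that $Z_{\mu'}$ contains no old demand. Follow the parents from $\mu'$ to obtain sweeps $\mu_0,\dots,\mu_p=\mu'$, where $\mu_0$ is initial of type $(r,0)$. Their types form the chain of scale $r$ up to $\theta$.

Since $B(x_{\mu'},R)\subseteq B(x_\mu,5R)$, after $\mu$ every old demand is closed or has a mark equal to or beyond $\theta$. From then on, it cannot be a candidate of any $\mu_i$, and it cannot be dropped at scale $r$.

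The trigger of each $\mu_i$ lies in $B(x_{\mu'},R)$, by the first item if $i<p$. If $\mu_i$ takes place after $\mu$, then its trigger is not old and was therefore released after $\mu$. For $i\geq1$, the sweep $\mu_{i-1}$ marked this trigger, so it also takes place after $\mu$. By downward induction, all $\mu_i$ take place after $\mu$, and their batches contain no old demand. The cause of $\mu_0$ consists of its trigger and of demands dropped at scale $r$ after the release of that trigger. None of these is old either.

For the third item, two sweeps with the same parent have the same type and share a demand in their histories. The same holds for two initial sweeps whose causes share a demand, since their scale is determined by the price at that demand's deadline. In both cases, the first item shows that the cylinders intersect, contrary to the second.
\end{proof}

An offline server is a \emph{resident} of $\mu$ if it stays in $B(x_\mu,2R_\mu)$ throughout $J_\mu$. Let $m_\mu\leq k$ be the number of residents. Let $W_\mu$ be the total $R_\mu$-weight of the offline moves in $J_\mu$ with an endpoint in $B(x_\mu,2R_\mu)$. A move has two endpoints, so Lemma~\ref{lem:cylinders} gives
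\begin{equation}\label{eq:weights}
 \sum_{\mu\text{ of type }(r,h)}W_\mu\leq2W(R(r,h)).
\end{equation}

\begin{lemma}[The offline schedule in a cylinder]\label{lem:tree}
Let $S$ be the set of points of $B(x_\mu,R_\mu)$ that an offline server occupies at some step of $J_\mu$. Some tree of length at most $6W_\mu+(m_\mu+1)R_\mu$ contains $x_\mu$ and $S$. If $S\neq\emptyset$, then $m_\mu+2W_\mu/R_\mu\geq1$.
\end{lemma}

\begin{proof}
We omit the index $\mu$. Consider the graph on $B(x,2R)$ whose edges are the offline moves in $J$ with both endpoints in this ball. Let $K$ be a component containing a point $v\in S$, and let $s$ be a server that occupies $v$ during $J$. If $s$ is a resident, then $K$ contains all its positions during $J$. Otherwise, some move in $J$ joins $K$ to a point outside $B(x,2R)$. A simple path in $K$ from $v$, followed by this move, has length more than $R$ and hence weight at least $R/2$. Different components use different residents and different moves. So at most $m+2W/R$ components intersect $S$, which proves the second claim.

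Take a spanning tree of each of these components, and connect it to $x$ by an edge of length at most $R$ unless it already contains $x$. In the spanning trees, the edges of weight zero have total length less than $R/2$. Every other edge has length at most $4R$, and thus at most four times its weight. The total length is at most $R/2+4W+R(m+2W/R)$.
\end{proof}

\paragraph*{Charging the sweeps}
A sweep of type $(r,h)$ is \emph{native} if following its parents leads to an initial sweep of type $(r,0)$. A sweep that is not native has type $(r,H)$ for some $r$, and its parent has type $(r/10,H)$. The next lemma pays for the residents of native sweeps.

\begin{lemma}[Residents see price changes]\label{lem:residents}
For every type $(r,h)$, the native sweeps of this type satisfy $\sum_\mu m_\mu\leq3\Var_r/r$.
\end{lemma}

\begin{proof}
Let $\mu$ be such a sweep. Its history contains the cause $D$ of an initial sweep of type $(r,0)$, performed at some step $t$. The set $D$ is $2r$-dense at a point $z$, which lies in $B(x_\mu,R_\mu)$ and within distance $r/100$ of the center of the initial sweep. Thus, $\rho_t(z)\in[0.99r,10.01r]$. Lemma~\ref{lem:change} gives a step $t'\in J_\mu$ with $|\rho_{t'}(z)-\rho_t(z)|>0.49r$.

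A resident $s$ stays within distance $3R_\mu\leq0.03r$ of $z$. Hence $g_s(t)\in[0.96r,10.04r]$ and $|g_s(t')-g_s(t)|>0.43r$. It follows that $g_s^r$ has variation at least $r/3$ on $J_\mu$. By Lemma~\ref{lem:cylinders}, the sweeps of one type that have $s$ as a resident have disjoint intervals. Summing over the servers proves the lemma.
\end{proof}

\begin{lemma}[Sweep accounting]\label{lem:sweeps}
The budgets of all sweeps sum to $\O(\Var)+\O(4^H)\cdot P+\O(10^H\log n)\cdot M$.
\end{lemma}

\begin{proof}
Let $\mu$ have type $(r,h)$. If $\mu$ has a parent $\lambda$, then $\lambda$ left a candidate behind, so $\PC_{x_\lambda}(Q_\lambda)>\beta_\lambda$. By Lemma~\ref{lem:cylinders}, the demands of $Q_\lambda$ that \OPT meets lie on the tree that Lemma~\ref{lem:tree} gives for $\mu$. Connecting $x_\lambda$ to this tree costs at most $R_\mu$, and so
\begin{equation}\label{eq:certificate}
 \beta_\lambda<P(Q_\lambda)+6W_\mu+(m_\mu+2)R_\mu.
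\end{equation}
We distinguish three cases.

\emph{Case 1: The sweep is initial.} Its cause $D$ has $\pi(D)\geq2r$. Either \OPT misses all of $D$, or the set $S$ in Lemma~\ref{lem:tree} is nonempty. In both events,
\[
 \beta_\mu=r\leq P(D)+2\cdot10^{H+2}\,W_\mu+m_\mu r.
\]

\emph{Case 2: The sweep is native and $h\geq1$.} By~\eqref{eq:parameters}, we have $2R_\mu\leq\beta_\lambda/2$. Therefore,~\eqref{eq:certificate} gives
\[
 \beta_\mu=4^{H-h+1}\beta_\lambda\leq2\cdot4^{H-h+1}\bigl(P(Q_\lambda)+6W_\mu+m_\mu R_\mu\bigr).
\]

\emph{Case 3: The sweep is not native.} By~\eqref{eq:parameters}, we have $\beta_\lambda\geq2kr/10=20kR_\mu$, and so $(m_\mu+2)R_\mu\leq\beta_\lambda/2$. The residents drop out of~\eqref{eq:certificate}, and
\[
 \beta_\mu=10\beta_\lambda\leq20\bigl(P(Q_\lambda)+6W_\mu\bigr).
\]

We now sum over all sweeps. The batches are disjoint, each occurs above at most once, and the causes are disjoint. The penalty terms thus contribute $\O(4^H)\cdot P$. For fixed $h$, inequality~\eqref{eq:weights} and Lemma~\ref{lem:scales} bound the sum of the $W_\mu$ by $\O(\log n)\cdot M$. Their coefficients sum over $h$ to $\O(10^H)$. Finally, by Lemma~\ref{lem:residents}, the resident terms of scale $r$ contribute at most
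\[
 3\Var_r\Bigl(1+\sum_{h=1}^H2\cdot4^{H-h+1}\cdot10^{h-H-2}\Bigr)=\O(\Var_r),
\]
because the sum is geometric with ratio $4/10$. Lemma~\ref{lem:scales} bounds the total over $r$ by $\O(\Var)$.
\end{proof}

\paragraph*{Competitive guarantee}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm pays for moving the base, for the dropped demands and for the sweeps. By Proposition~\ref{prop:variation}, Lemma~\ref{lem:drops}, Observation~\ref{obs:cost} and Lemma~\ref{lem:sweeps},
\[
 \ALG\leq\O(k)\cdot\OPT+\O(\Var)+\O(4^H)\cdot P+\O(10^H\log n)\cdot M\leq\O(k+10^H\log n)\cdot\OPT.
\]
Since $H\leq\sqrt{\log_2k}+2$, Lemma~\ref{lem:reduction} gives the theorem.
\end{proof}

\begin{remark}
The algorithm has a polynomial-time version, provided that the times $b_j$ in Lemma~\ref{lem:reduction} can be computed efficiently. The values $T(x)$ and $T^+(x)$ and the next base are given by offline $k$-server problems with terminal costs, which are minimum-cost flow problems. For a sweep, apply the $2$-approximation of Goemans and Williamson~\cite{GW95} to each prefix, and stop at the first prefix whose solution costs more than $2\beta$. This batch has $\PC_x(Q)>\beta$. The solution for the preceding prefix, with one more edge, handles it at cost at most $2\beta+5R$. Only the constant in Observation~\ref{obs:cost} changes.
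\end{remark}

\section{The upper bound for few servers}\label{sec:few}

We keep the probing algorithm and replace the second layer by the level scheme of Azar and Touitou~\cite{AT20}, using the prices as opening costs.

\paragraph*{The forest algorithm}
For a set $Q$ of demands, let $F_t(Q)$ be the minimum, over all forests of rooted trees, of the sum of three terms: the prices $\rho_t$ of the roots, the length of the forest, and the penalties of the demands of $Q$ that are not on it. By Lemma~\ref{lem:prices}, the algorithm can close $Q$ at step $t$ by round trips at cost at most $8F_t(Q)$.

Every open demand has a \emph{level}, initially $-\infty$. Consider the deadline step $t$ of an open demand $q$. If $\rho_t(v_q)=0$, then $q$ is closed at no cost. Otherwise, $q$ triggers a \emph{service} of level
\[
 i=\max\bigl\{\operatorname{level}(q),\,\lceil\log_2F_t(\{q\})\rceil\bigr\}.
\]
The candidates are all open demands of level at most $i$, sorted by deadline. The batch is the longest prefix $Q$ with $F_t(Q)\leq2^i$; it contains $q$. The algorithm closes the batch at cost at most $8\cdot2^i$ and raises the other candidates to level $i+1$.

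\begin{proof}[Proof of Theorem~\ref{thm:few}]
By Lemma~\ref{lem:reduction} and Proposition~\ref{prop:variation}, it suffices to bound the sum of $2^i$ over all services.

Associate with a service $\mu$ of level $i$ a set $Z$ and a step $t$ as follows. If its trigger $q$ has level less than $i$, let $Z=\{q\}$ and let $t$ be the step of $\mu$. Otherwise, $q$ received its level from a service of level $i-1$, the \emph{parent} of $\mu$. Let $t$ be the step of the parent, and let $Z$ be its batch together with the next candidate. In both cases, $F_t(Z)>2^{i-1}$. Let $J$ be the interval from the first release in $Z$ to the step of $\mu$. The windows of the demands in $Z$ contain $t$ and lie in $J$.

After a service of level $i$, all open demands have level more than $i$. The trigger of any later service of level $i$ is thus released afterwards. Its parent, if it has one, then also takes place afterwards and has only candidates released afterwards. Hence, the intervals $J$ of one level are disjoint. In particular, no service is the parent of two services.

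For each offline server $s$, partition the steps greedily into blocks. A block starting at step $a$ has \emph{size} $\gamma=g_s(a)$. It lasts as long as the movement of $s$ plus the variation of $g_s$ since step $a$ is at most $\gamma/10$. The size of the last block is at most the total variation of $g_s$. So the sizes of all blocks sum to at most $11(\Var+M)=\O(k)\cdot\OPT$.

A demand is \emph{inner} for a block of $s$ if $s$ meets it and its window lies in the block. The points that $s$ occupies in the block lie on a tree of length at most $\gamma/10$, and their prices stay in $[0.8\gamma,1.2\gamma]$ during the block. If $\gamma>0$, Lemma~\ref{lem:change} shows that the inner demands are not $\gamma$-dense at any point. By Lemma~\ref{lem:dense}, their total penalty is less than $2\gamma$. Let $E$ consist of the demands that \OPT misses and the inner demands of blocks of positive size. Then $\pi(E)=\O(k)\cdot\OPT$.

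We now construct a solution for $F_t(Z)$. It pays the penalties of $Z\cap E$. Inner demands of blocks of size zero lie at points of price zero and are covered for free. Every remaining demand is met during $J$ by a server whose block containing $t$ does not contain $J$. Take the positions of these servers at step $t$ as roots, and connect the points they occupy during $J$ to the roots by a forest of their moves. This gives
\[
 2^{i-1}<\sum_{q\in Z\cap E}\pi_q+\sum1.1\gamma+\sum\ell,
\]
where the second sum is over at most $k$ blocks that contain $t$ but not $J$, and the third is over the lengths of fewer than $n$ offline moves in $J$.

Delete the blocks with $\gamma<2^i/(16k)$ and the moves with $\ell<2^i/(16n)$. Also delete the last demand of $Z$ if its penalty is less than $2^i/16$. The remaining terms sum to more than $2^i/4$, and they still do when each is capped at $2^i$.

We sum the capped terms over all services, using that the intervals of one level are disjoint. A block occurs at most twice per level and only if $2^i\leq16k\gamma$, so it contributes $\O(\gamma\log(2k))$. A move occurs at most once per level and only if $2^i\leq16n\ell$, so it contributes $\O(\ell\log n)$. A demand $q\in E$ occurs as the last element of $Z$ at most once per level and only if $2^i\leq16\pi_q$. It occurs at most once as a member of a parent's batch. It therefore contributes $\O(\pi_q)$. The total is $\O(k\log(2k))\cdot\OPT+\O(\log n)\cdot M$, as required.
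\end{proof}

\section{Discussion and future work}

Theorem~\ref{thm:main} shows that delay and deadlines change the deterministic competitive ratio of the $k$-server problem by only a constant factor, unless the number of points is almost exponential in $k$ or larger. We have not proved the bound $\O(k+\log n)$ for all $k$ and $n$. A factor of $\O(\log\log n)$ remains when $k$ is close to $\log n$. This loss arises in the second layer. By Proposition~\ref{prop:variation}, it would suffice to find a second layer of cost $\O(\Var)+\O(k+\log n)\cdot\OPT$. We also do not determine the optimal dependence on $n$.

We made no attempt to optimize constants. On uniform metrics, the coefficient of $k$ is $2$ for delay and $1$ for deadlines~\cite{KMWW20,MTW26}. It would be interesting to know whether the same coefficients can be attained on every metric, up to an additive term polylogarithmic in $n$.

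\end{document}
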